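# DEGENERATION OF CALABI–YAU METRICS WITHOUT A POLARIZATION

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hayakawa's criterion decides when a semistable degeneration of polarized Calabi–Yau manifolds is at finite Weil–Petersson distance. We prove a criterion for the whole space of Ricci-flat Kähler metrics of volume one on Calabi–Yau manifolds. Here the complex structure and the Kähler class both vary, and no algebraic family is given. A degeneration has a limit in the Weil–Petersson completion if and only if it converges in the Gromov–Hausdorff sense to a Calabi–Yau variety with canonical singularities. More precisely, the completion maps properly, and with finite fibres, onto the Gromov–Hausdorff closure.

**Contents**

Introduction

1. Weil–Petersson Distance and Diameter
2. The $\bar\partial$-equation near a Limit
3. Central Fibre
4. Polarization of Nearby Fibres
5. Limiting Mixed Hodge Structure and the Completion
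6. Examples

## Introduction

In Koiso's work [Ks] the Weil–Petersson metric is the $L^2$ metric on a space of Einstein metrics. For Calabi–Yau manifolds with a fixed polarization, Tian [Ti] expressed it by periods. Hayakawa [Ha] and Wang [Wa] then proved that a semistable degeneration is at finite distance exactly when a component of its central fibre has $h^{n,0}\neq0$.

Tosatti [To] and Takayama [Ta] related this condition to canonical singularities and to bounded diameter. Zhang [Zh] studied the Gromov–Hausdorff completion of polarized moduli spaces. Wang's conjectural criterion over bases of higher dimension was proved in part by Lee [Le], and recently by Monnee [Mo].

These results concern holomorphic families with a fixed polarization. A Ricci-flat metric also depends on a Kähler class. A sequence of such metrics need not come with any family, and its Kähler classes may leave every bounded set. For K3 surfaces the Torelli theorem overcomes this, and the completion is known by Kobayashi–Todorov [KT] and Anderson [An]. We treat every dimension.

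A *Calabi–Yau manifold* will be a compact connected Kähler manifold of dimension $n\ge2$ with trivial canonical bundle. We assume nothing about projectivity, holonomy or Hodge numbers. Let $\mathcal M$ be the set of isometry classes of Ricci-flat Kähler metrics of volume one on such manifolds. Let $\overline{\mathcal M}$ be its Weil–Petersson completion, and let $\mathcal Z$ be its closure in the Gromov–Hausdorff space of compact metric spaces. A *degeneration* is any smooth family of these metrics over a half-open interval or a punctured disc.

**Theorem.** *The identity of $\mathcal M$ extends to a continuous, proper, surjective map $\Pi:\overline{\mathcal M}\to\mathcal Z$ with finite fibres. Moreover:*

1. *A degeneration converges in $\overline{\mathcal M}$ if and only if it converges in the Gromov–Hausdorff sense to a compact normal Kähler space of dimension $n$ with canonical singularities and trivial canonical bundle.*
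2. *A subset of $\mathcal M$ is relatively compact in $\overline{\mathcal M}$ if and only if its diameters are bounded. Closed balls in $\overline{\mathcal M}$ are compact.*

A resolution of the limit in (1) has $h^{n,0}=1$, so this limit takes the place of the distinguished component in Hayakawa's theorem. The map $\Pi$ is not injective in general (Section 6). The proof gives no effective upper bound for the distance in terms of the diameter.

Section 1 contains the easy half: the diameter stays bounded at bounded distance. Sections 2 and 3 describe the limit spaces. For polarized limits this description is due to Donaldson–Sun [DS], and for unpolarized tangent cones to Liu–Székelyhidi [LS]. Unpolarized limits and finiteness of deformation types are the subject of the recent preprint [HF], and we claim no priority for Theorem 3.2. We include a proof, together with the uniform estimate of Proposition 2.3, which is needed later.

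Sections 4 and 5 contain the main step. After a small rotation of the complex structure, all metrics near a given limit lie in finitely many projective families. Hayakawa's Hodge-theoretic argument applies to these families, and a transport of Kähler classes then gives Weil–Petersson convergence. Section 6 gives examples.

## 1. Weil–Petersson Distance and Diameter

We write $dd^c=2\sqrt{-1}\partial\bar\partial$ and $\Delta=\operatorname{tr}_\omega dd^c$. A holomorphic volume form is denoted by $\Omega$. On a Ricci-flat Calabi–Yau manifold all holomorphic forms are parallel.

**Definition 1.1.** The length of a smooth path $g_u$ of Calabi–Yau metrics of volume one is $\int\|\dot g_u\|_{L^2(g_u)}du$. The distance $d_{WP}\in[0,\infty]$ on $\mathcal M$ is the infimum of the total lengths of finite chains of such paths, whose endpoints are matched by isometries.

**Proposition 1.2.** *There is $C=C(n)$ such that*
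$$|\log\operatorname{diam}g_1-\log\operatorname{diam}g_0|\le C\,(1+d_{WP}(g_0,g_1)).$$
*On each set of metrics of bounded diameter, the identity is uniformly continuous from $d_{WP}$ to the Gromov–Hausdorff distance.*

*Proof.* Let $d_u,\mu_u,D_u$ be the distance, measure and diameter of $g_u$. Almost everywhere, $|\partial_ud_u(x,y)|$ is at most the integral of $|\dot g|$ along the minimal geodesic from $x$ to $y$. The segment inequality [CC1, Theorem 2.11] gives
$$\iint|\partial_ud_u|\,d\mu_u\,d\mu_u\le CD_u\|\dot g\|_{L^1}.$$
Also $|\dot\mu|\le C|\dot g|\mu$. Hence $m=\iint d_u\,d\mu_ud\mu_u$ satisfies $|\dot m|\le CD_u\|\dot g\|_{L^2}$. By Bishop–Gromov, $4^{-2n-1}D_u\le m\le D_u$. This proves the first claim.

Along a path of small length $\ell$, the same estimates give
$$\|\mu_1-\mu_0\|\le C\ell,\qquad\iint|d_1-d_0|\,d\mu_1d\mu_1\le CD_0\ell.$$
Fix $\varepsilon>0$ and choose $K$ points independently according to $\mu_1$. For $K=K(\varepsilon,D_0,n)$ large and then $\ell$ small, with positive probability they are $\varepsilon$-dense for both metrics, and their mutual distances agree within $\varepsilon$. This proves the second claim. ∎

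Thus $\Pi$ is defined and continuous.

On the base of a smooth polarized family put $|v|_{WP}^2=-\partial_v\bar\partial_v\log\|\Omega\|^2$. Up to a constant this is $\|\mu\|_{L^2}^2$, where $\mu$ is the harmonic Kodaira–Spencer form for the polarized metric of volume one [Ti]. We also need other Kähler classes.

**Lemma 1.3.** *Let $t(u)$ be a smooth path in the base, and let $\beta(u)$ be a smooth path of Kähler classes of volume one on the fibres over it. The corresponding path in $\mathcal M$ has length at most $C\int(|\dot t|_{WP}+q^{1/2})\,du$, where*
$$q=\Big|\int(\dot\beta^{1,1})^2\beta^{n-2}\Big|+\int\dot\beta^{2,0}\,\dot\beta^{0,2}\,\beta^{n-2}.$$

*Proof.* Let $\omega\in\beta$ be Ricci-flat, and normalize $|\Omega|=1$. Trivialize the family along the path so that the variation $\mu$ of the complex structure is $\omega$-harmonic at each time. Then $\mu\lrcorner\Omega$ is harmonic. So is $\dot\omega^{0,2}$, which is a constant multiple of $\mu\lrcorner\omega$.

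Since $\dot\Omega=\mu\lrcorner\Omega+f\Omega$ is closed, $f$ is constant. As the volume is one, the volume form does not vary. Therefore $\dot\omega^{1,1}$ is closed and primitive, hence harmonic. The Hodge–Riemann relations give $\|\dot\omega\|^2\le Cq$.

Write $\mu\lrcorner\Omega=\xi+\omega\wedge\nu$ with $\xi$ primitive. Differentiating $\omega\wedge\Omega=0$ gives $|\nu|\le C|\dot\omega^{0,2}|$. The number $|\dot t|^2_{WP}$ is computed by the cup product, and it equals $\|\xi\|^2-\|\omega\wedge\nu\|^2$. Thus $\|\mu\|^2\le C(|\dot t|_{WP}^2+q)$. Finally $|\dot g|\le C(|\mu|+|\dot\omega|)$. ∎

## 2. The $\bar\partial$-equation near a Limit

In this section and the next the volume is not normalized. We fix $\kappa>0$ and consider Calabi–Yau metrics of diameter at least $100$ with $\operatorname{Vol}B(x,r)\ge\kappa r^{2n}$ for $r\le100$. A sequence in $\mathcal M$ with bounded diameters satisfies this after a fixed rescaling.

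On balls of radius at most $10$, the Sobolev, Poincaré, weak Harnack and Cheng–Yau inequalities hold with uniform constants. If $u$ is harmonic and $\eta=\bar\partial u$, then $\Delta|\eta|^2=2|\nabla\eta|^2$. So $|\eta|$ satisfies the mean value inequality, and for compactly supported $f$,
$$\int|\nabla\eta|^2f^2\le4\sup|\eta|^2\int|\nabla f|^2.\tag{2.1}$$
On an open subset of such a ball, let $\hat u$ be the harmonic function with the boundary values of a given $u\in W^{1,2}$. It minimizes $\|\bar\partial\,\cdot\|_{L^2}$, so
$$\|u-\hat u\|_{L^2}+\|\bar\partial\hat u\|_{L^2}\le C\|\bar\partial u\|_{L^2}.\tag{2.2}$$

Let $(X_i,p_i)\to(Z,p)$ be a pointed limit. We use the following facts from [CC1], [CC2] and [CN].

* The volumes converge. The regular set $R\subset Z$ is open, and after passing to a subsequence the Calabi–Yau structures converge smoothly on it.
* Any two points of $R$ are joined by almost minimizing paths in $R$.
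* The $\varepsilon$-neighbourhood of $Z\setminus R$ has locally volume $O(\varepsilon^{4-\tau})$ for every $\tau>0$. Hence there are cut-off functions $\chi\to1$, supported in $R$, with $\nabla\chi\to0$ in $L^3_{loc}$.
* Limits of balls whose volume ratios become constant are conical.

A function on an open subset of $Z$ is called *holomorphic* if it is continuous, and holomorphic on $R$.

**Lemma 2.1.** *Let $O\subset Z$ be open. Let $O^\circ$ be the complement in $O\cap R$ of an analytic set of codimension at least two.*

1. *If $w\ge0$ is locally Lipschitz on $O^\circ$, $\Delta w\ge-C$ and $w\in L^6$, then $w$ is locally bounded in $O$.*
2. *A bounded function on $O^\circ$ with constant Laplacian extends to a locally Lipschitz function on $O$.*

*Proof.* The analytic set also has cut-off functions with $\nabla\chi\to0$ in $L^3_{loc}$. Since $\int w^2|\nabla\chi|^2\to0$, Caccioppoli's inequality shows that $w\in W^{1,2}_{loc}$ and that the inequality holds weakly. Apply this first across the analytic set and then across $Z\setminus R$. Moser iteration gives (1). The same argument and the gradient estimate on $Z$ [Ji] give (2). ∎

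The next lemma is a three-circle argument.

**Lemma 2.2.** *There is $C_1=C_1(n,\kappa)$ with the following property. Let $0<s\le r\le1$, $b\ge1$ and $b'=C_1b(r/s)^{1/8}$. Let $J$ be a smooth function near $\overline{B(x,8r)}$ with*
$$|J|\le1,\qquad\|\bar\partial J\|_{L^2(B(x,8r))}\le s^{2n}e^{-5b'}.$$
*If $|J|\ge e^{-b}$ on at least half of $B(x,r)$, then $|J|\ge e^{-b'}$ on at least half of $B(x,s)$.*

*Proof.* Write $B_\rho=B(x,\rho)$, and put $w=-\log\frac12(|\hat J|^2+e^{-4b'})\ge0$. Then $dd^cw\le h\omega$, where
$$h=Ce^{4b'}\big(|\nabla\hat J||\bar\partial\hat J|+|\nabla\bar\partial\hat J|\big).$$
By (2.1) and (2.2), $\int_{B_{4r}}h\le\varepsilon s^{2n}$, with $\varepsilon$ as small as we wish if $C_1$ is large. Also $|J-\hat J|\le e^{-2b'}$ outside a set of volume $\frac18\operatorname{Vol}B_s$.

For $s\le\rho\le r$, let $a(\rho)$ be one plus the mean of $w$ on $B_\rho$. Solve $\Delta v=-nh$ on $B_{4\rho}$ with zero boundary values. Then $v\ge0$ has mean at most $C\varepsilon$, and $w+v$ is superharmonic. The weak Harnack inequality gives $a(r)\le Cb$. For some $p>1$ it also bounds the $L^p$ mean of $w$ on $B_{2\rho}$ by $Ca(\rho)$.

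We claim that, for suitable $\Lambda$ and $\varepsilon$,
$$a(\rho/\Lambda)\le\Lambda^{1/8}a(\rho)\tag{2.3}$$
whenever the volume ratios at $x$ for the radii $\varepsilon\rho$ and $8\rho$ differ by at most $\varepsilon$.

Fix $\Lambda$, take counterexamples with $\varepsilon\to0$, and rescale to $\rho=1$. The balls converge to a ball in a cone with radial function $\varrho$. The functions $w/a(1)$ are bounded in $L^p$, and their Laplacians are bounded in $L^1$ on compact sets of regular points. So a subsequence converges in $L^1(B_1)$. The limit $w_\infty\ge0$ has mean at most one and is plurisuperharmonic on the regular set.

Rotating $\varrho\partial_\varrho$ by the complex structure gives a Killing field $\xi$, and $(\varrho\partial_\varrho)^2w_\infty+\xi^2w_\infty\le0$. The flow of $\xi$ preserves $\varrho$ and the volume. It is complete almost everywhere, because the singular set has Minkowski codimension greater than one. Hence the mean $m(\tau)$ of $w_\infty$ over $\{\varrho=e^\tau\}$ is concave for $\tau<0$. It is nonnegative, and it is bounded by $C(n)$ somewhere in $[-2,-1]$. So $m(\tau)\le C(n)|\tau|$ for $\tau\le-2$, and the mean of $w_\infty$ on $B_{1/\Lambda}$ is at most $C(n)\log\Lambda$. For large $\Lambda$ this proves (2.3).

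By Bishop–Gromov, (2.3) holds at all but a bounded number of the radii $r\Lambda^{-j}$. At the others, $a(\rho/\Lambda)\le\Lambda^{2n}a(\rho)$. Thus $a(s)\le Cb(r/s)^{1/8}\le b'/8$. So $w\le b'/2$ on three quarters of $B_s$, and the lemma follows. ∎

**Proposition 2.3.** *Suppose that near $p$ there is a holomorphic map $F$ to $\mathbf C^n$ with $F^{-1}(0)=\{p\}$, whose Jacobian is nonzero almost everywhere. For every $r>0$ there are $r'>0$ and $C$, depending only on $Z,F,\kappa,r$, such that the following holds for large $i$. Every $\bar\partial$-closed $(0,1)$-form $\eta\in L^2(B(p_i,r))$ equals $\bar\partial v$ on $B(p_i,r')$, with $\|v\|_{L^2}\le C\|\eta\|_{L^2}$.*

*In particular, every holomorphic function near $p$ is, on a smaller ball, a uniform limit of holomorphic functions on balls in the $X_i$.*

*Proof.* We have no pseudoconvex domain in $X_i$, so we solve the equation approximately and iterate.

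*Step 1: an almost holomorphic map.* Rescale the metric so that $r\ge2$ and $F$ is defined on $B(p,2)$. Multiply $F$ by a constant so that $|F|>2$ on $\overline{B(p,1)}\setminus B(p,\frac12)$. Transplant $\chi F$ to $X_i$ and apply (2.2). This gives harmonic maps $G_0$ on $B(p_i,1)$ which converge uniformly to $F$, with $|G_0|,|\nabla G_0|\le A$ and $\sup|\bar\partial G_0|\to0$.

Let $G$ be a harmonic map from an open subset of $B(p_i,1)$ to $\mathbf C^n$, with $|G|,|\nabla G|\le2A$. Put
$$t=|G|^2,\qquad U_a=\{t<a\},\qquad J=c\,\partial G^1\wedge\dots\wedge\partial G^n/\Omega,$$
where $c=c(A)$ makes $|J|\le1$. For $\frac12<a\le1$, call $(G,a)$ *$\rho$-good* if:

* $\{t\le a\}$ is compact;
* $|\bar\partial G|\le\delta:=e^{-\rho^{-3}}$;
* $|J|\ge e^{-1/\rho}$ on half of each $\rho$-ball contained in $U_a$.

Apply Lemma 2.2 starting from the radius $1/40$. It shows that for each small fixed $\rho$, the pair $(G_0,1)$ is $\rho$-good for large $i$.

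Now let $(G,a)$ be $\rho$-good, with $\rho$ small in terms of $n,\kappa,A$. Put
$$\sigma=\rho^{1/2},\qquad s=\rho^8,\qquad k=c_0s^{-2},\qquad\theta=e^{-\rho^{-2}},$$
where $c_0$ is a small constant. Since $|\bar\partial J|\le C|\nabla\bar\partial G|$, (2.1) and Lemma 2.2 give
$$|J|\ge\exp(-C\rho^{-15/8})\ \text{ on half of }B(x,s'),\qquad x\in U_{a-\sigma},\ s\le s'\le\rho.\tag{2.4}$$

*Step 2: the basic estimate.* Use a weight $e^{-\lambda(t)}$ with $1\le\lambda'\le3k$ and $0\le\lambda''\le3k$. We claim that $(0,1)$-forms $\alpha$ with compact support in $U_{a-\sigma}$ satisfy
$$\|\bar\partial\alpha\|_\lambda^2+\|\bar\partial_\lambda^*\alpha\|_\lambda^2\ge\theta\|\alpha\|_\lambda^2+\int\lambda''|\langle\alpha,\bar\partial t\rangle|^2e^{-\lambda}.\tag{2.5}$$

We have $\sqrt{-1}\partial\bar\partial t\ge(c'|J|^2-C|\nabla\bar\partial G|)\,\omega$. Put
$$f=|\alpha|e^{-\lambda/2},\qquad\mathcal E=\|\nabla^{0,1}\alpha\|_\lambda^2+c'\int|J|^2f^2.$$
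By the Bochner–Kodaira formula, the left side of (2.5) is at least
$$\mathcal E-Ck\int|\nabla\bar\partial G|f^2+\int\lambda''|\langle\alpha,\bar\partial t\rangle|^2e^{-\lambda}.$$
As the Ricci curvature vanishes, the squared norms of the $(1,0)$ and $(0,1)$ covariant derivatives of $\alpha$ differ by a multiple of $\int f^2\Delta\lambda(t)$. Hence
$$\|\nabla f\|^2\le C(\mathcal E+k\|f\|^2).$$
The Poincaré inequality on $s$-balls and (2.4) give
$$\|f\|^2\le Cs^2\|\nabla f\|^2+\exp(C\rho^{-15/8})\,\mathcal E.$$
For small $c_0$ these two inequalities imply $2\theta\|f\|^2\le\mathcal E$. By (2.1), the negative term above is at most $Ck\delta\|f\|\|\nabla f\|\le\mathcal E/2$. This proves (2.5).

*Step 3: an approximate solution.* Let $\eta\in L^2(U_a)$ be $\bar\partial$-closed. We shall find $v$ such that, in $L^2(U_{a-5\sigma})$,
$$\|v\|\le e^{\rho^{-2}}\|\eta\|,\qquad\|\eta-\bar\partial v\|\le e^{-\rho^{-7}}\|\eta\|.\tag{2.6}$$
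Let $m(t)$ increase smoothly from $0$ for $t\le a-5\sigma$ to $1$ for $t\ge a-4\sigma$, with $m'\le2/\sigma$. Let $\lambda=t$ for $t\le a-5\sigma$, and let $\lambda''=km^2$.

By (2.5) and the Hahn–Banach theorem, $\eta=\bar\partial v+\bar\partial_\lambda^*\xi$ on $U_{a-\sigma}$, with $\|v\|_\lambda\le\theta^{-1/2}\|\eta\|$. The form $\zeta=\eta-\bar\partial v$ is killed by $\bar\partial$ and $\bar\partial^*_\lambda$, so it is smooth. Pair it with $\bar\partial(\chi_0^2v)$ for a cut-off function $\chi_0(t)$. This gives $\|\zeta\|_\lambda\le\theta^{-1}\|\eta\|$ on $U_{a-2\sigma}$.

We now change the weight, as in Berndtsson–Charpentier [BC]. Let $\nu=0$ for $t\le a-5\sigma$, and let $\nu'=\frac12\sqrt k\,m$. Let $\chi_1(t)$ be a cut-off function equal to $1$ on $U_{a-3\sigma}$ and supported in $U_{a-2\sigma}$. Apply (2.5) to $\alpha=\chi_1\zeta$ with the weight $\lambda+\nu$.

The term $\nu'\langle\alpha,\bar\partial t\rangle$ in $\bar\partial^*_{\lambda+\nu}\alpha$ is absorbed by the right side, because $(\lambda+\nu)''\ge4\nu'^2$. The other terms are supported where $d\chi_1\ne0$, and there $\nu\ge\frac12\sqrt k\sigma$. So
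$$\int_{U_{a-5\sigma}}|\zeta|^2\le C\theta^{-3}\sigma^{-2}e^{-\sqrt k\sigma/2}\|\eta\|^2.$$
Since $\sqrt k\sigma=\sqrt{c_0}\,\rho^{-15/2}$, this proves (2.6).

*Step 4: iteration.* Apply (2.6) to the components of $\bar\partial G$, and let $G'$ be the harmonic replacement of $G-v$ on $U_{a-5\sigma}$. On $U_{a-6\sigma}$ we have
$$|\bar\partial G'|\le e^{-\rho^{-6}},\qquad|G'-G|_{C^1}\le\delta^{1/2}.$$
By (2.4) with $s'=\rho^2$, the pair $(G'|_{U_{a-6\sigma}},a-7\sigma)$ is $\rho^2$-good.

Start from a small $\rho_0$ and put $\rho_{j+1}=\rho_j^2$. The total changes of $G$ and of $a$ are small, so all the domains contain a fixed ball $B(p_i,r')$. Given $\eta$, apply (2.6) at each stage to the remainder from the previous stage. For $j\ge1$ the correction has norm at most $\exp(\rho_j^{-2}-\rho_j^{-7/2})\|\eta\|$. The sum of the corrections is the required solution.

For the last assertion, transplant $\chi f$ for a holomorphic function $f$, and correct it by the first assertion. The resulting holomorphic functions converge in $L^2$, and hence locally uniformly. ∎

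## 3. Central Fibre

We use two known theorems.

**Theorem (Liu–Székelyhidi [LS, Theorem 1]).** *Every tangent cone of $Z$ is homeomorphic to a normal affine variety.*

The homeomorphism in [LS] is given by holomorphic functions on the cone.

**Theorem (Fujino [Fu, Theorem 1.8]).** *Let $Y\to V$ be a projective morphism to a Stein space, and let $v\in V$. Let $(Y,B)$ be a klt pair with real coefficients such that $K_Y+B$ is big over $V$. Then $(Y,B)$ has a log canonical model over a neighbourhood of $v$.*

**Lemma 3.1.** *Each $p\in Z$ has arbitrarily small neighbourhoods $U$ with a proper, locally Lipschitz, holomorphic surjection $\pi:U\to V$ such that:*

1. *$V$ is a normal space with a finite map $F$ onto a ball $\mathbf B\subset\mathbf C^n$;*
2. *the preimage $W$ of the complement of some hypersurface of $V$ is dense in $U$, lies in $R$, and is mapped biholomorphically;*
3. *$V$ has canonical singularities, and $\Omega$ generates $K_V$.*

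*Proof.* Take a tangent cone at $p$ along scales $r_j\to0$. By Noether normalization, Proposition 2.3 applies at its vertex. It applies to every sequence $(X_{i_j},r_j^{-2}g)$ with $i_j$ large enough.

Hence, for one large $j$ and all large $i$, there are holomorphic maps $F_i$ on $B(p_i,r'r_j)$ which are uniformly close to the Noether normalization. Over a small ball $\mathbf B$ they are proper. A subsequence converges to a proper map $F:U\to\mathbf B$ with $p\in U$. Its Jacobian does not vanish identically. As the regular part of a ball is connected, it is nonzero almost everywhere.

The Jacobians $J_i$ are uniformly bounded, and therefore so are the degrees of the $F_i$. The functions $D_i(z)=\prod_{F_i(x)=z}J_i(x)$ extend from the regular values to uniformly bounded holomorphic functions on $\mathbf B$. The image of $\{|J_i|<\varepsilon\}$ has volume $O(\varepsilon^2)$. So a subsequence of the $D_i$ converges to some $D\not\equiv0$.

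Since $|D_i\circ F_i|\le C|J_i|$, the $F_i$ are uniformly bi-Lipschitz on each sheet over a ball relatively compact in $\{D\neq0\}$. By Calabi's estimate the metrics on the sheets converge smoothly. Thus $W=F^{-1}\{D\ne0\}$ lies in $R$ and is a finite covering of $\{D\neq0\}$.

By Grauert–Remmert, $W$ extends to a normal space $V$ finite over $\mathbf B$. Shrink $\mathbf B$ and embed $V$ in some $\mathbf C^N$. By Riemann's theorem and Lemma 2.1, the coordinates extend from $W$ to locally Lipschitz functions on $U$. This defines $\pi$, which is proper because $F$ is.

The form $\Omega$ is square integrable, so it extends holomorphically to every resolution of $V$. Local coordinates $z$ at a smooth point of $V$ are Lipschitz on $U$, so $dz_1\wedge\dots\wedge dz_n/\Omega$ is bounded. Thus $\Omega$ has no zero on the smooth locus of $V$. This proves (3). ∎

**Theorem 3.2.** *With its holomorphic functions, $Z$ is a normal complex space with canonical singularities and trivial canonical bundle. Locally $\omega=dd^c\phi$, with $\phi$ Lipschitz and strictly plurisubharmonic.*

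*Proof.* Take $\pi:U\to V$ as in Lemma 3.1. We shrink $V$ around $\pi(p)$ when necessary.

*A model adapted to $\omega$.* As $F$ is Lipschitz, $F_*\omega$ has finite mass. By Skoda–El Mir it extends to a current $dd^c\Phi$ on $\mathbf B$, and $\omega\le dd^c(\Phi\circ F)$ on $W$. So $\omega$ has locally finite mass on a projective resolution $Y\to V$. Its trivial extension $T$ to $Y$ is closed and positive.

Canonical singularities are rational. By the exponential sequence, $T$ differs by a $dd^c$-exact current from an effective real divisor $B$. Choose $\varepsilon>0$ with $(Y,\varepsilon B)$ klt. Every divisor on $Y$ is big over $V$, so this pair has a log canonical model $V'$.

The log canonical class of $V'$ is ample over $V$. It is therefore represented by the restriction $\omega'$ of a product Kähler metric under an embedding $V'\subset\mathbf C^N\times\prod\mathbf P^{N_j}$. Let $Y\xleftarrow{a}\hat Y\xrightarrow{b}V'$ be a common resolution. Then
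$$a^*[\operatorname{div}\Omega]+\varepsilon a^*T=b^*\omega'+[N]+dd^c\varphi,\tag{3.1}$$
with $N$ effective and $b$-exceptional. Locally $\varphi$ is a difference of plurisubharmonic functions, so it lies in $L^6$ for the measure $|\Omega\wedge\bar\Omega|$. On $V'$ it is $\omega'$-plurisubharmonic outside a set of codimension two, so it is bounded above.

The meromorphic maps from $U\cap R$ to $Y$ and $\hat Y$ are holomorphic on a set $U^\circ$ as in Lemma 2.1. They are local isomorphisms there, since $\Omega$ pulls back to a form without zeros. So the left side of (3.1) restricts to $\varepsilon\omega$ on $U^\circ$. As $\varphi$ is bounded above, $N$ does not meet $U^\circ$.

*The Schwarz lemma.* Put $e=\operatorname{tr}_\omega\omega'$. On $U^\circ$ we have $\Delta\varphi=n\varepsilon-e$, and the Chern–Lu inequality gives $\Delta\log(1+e)\ge-Ae$. In local coordinates on $\hat Y$,
$$\omega'\le C|\operatorname{Jac}F|^{-2}dd^c|F|^2\le C|\operatorname{Jac}F|^{-2}\omega,$$
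so $\log(1+e)\in L^6$. Apply Lemma 2.1 to the positive parts of $-\varphi$ and of $\log(1+e)-A\varphi$. It follows that $\varphi$ and $e$ are locally bounded.

Hence $\pi$ lifts to a proper, locally Lipschitz surjection $\pi':U\to V'$. Over small open subsets of $V'$ the form $\omega$ has a bounded potential $\phi$, which is Lipschitz by Lemma 2.1. The fibres of $\pi'$ are connected. Indeed, by normality a connected open subset of $V'$ stays connected when a proper analytic subset is removed, and so its preimage has a dense connected subset.

*Injectivity.* Suppose that a fibre $E=\pi'^{-1}(y)$ has more than one point. Let $q\in E$ maximize $\phi$. Apply Lemma 3.1 at $q$ to obtain $\pi_q:U_q\to V_q$ and $F_q$, with $U_q$ small and $E\not\subset U_q$. By normality, $\pi'=h\circ\pi_q$ with $h$ holomorphic.

The point $\pi_q(q)$ is not isolated in $h^{-1}(y)$. Otherwise its preimage would be a compact, open, proper subset of the connected set $E$. So $h^{-1}(y)$ contains a nonconstant holomorphic disc centred at $\pi_q(q)$.

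The plurisubharmonic extension of $\phi$ to $V_q$ is $\phi^*(z)=\max_{\pi_q^{-1}(z)}\phi$. On the disc it is maximal at the centre, so it is constant. But $\phi^*-c|F_q|^2$ is also plurisubharmonic for small $c>0$, since $F_q$ is Lipschitz. Thus $F_q$ is constant on the disc, which contradicts its finiteness.

So $\pi'$ is a homeomorphism. By normality it identifies the holomorphic functions. The last paragraph of the proof of Lemma 3.1 applies to $V'$. Finally $\omega\ge c\,\omega'$, so $\phi$ is strictly plurisubharmonic. ∎

In particular, Proposition 2.3 applies at every point of $Z$. By Richberg's smoothing [Ri], $Z$ is a Kähler space.

## 4. Polarization of Nearby Fibres

Fix a metric space $Z\in\mathcal Z$. A *limit structure* is a parallel complex structure $I$ on $R$ which arises as a limit $(X_i,g_i,I_i)\to(Z,I)$ with $g_i\in\mathcal M$. By a diagonal argument, the limit structures form a compact set.

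Consider such a sequence. By Theorem 3.2, $Z$ is a finite polyhedron. So the Gromov–Hausdorff approximations $\psi_i:X_i\to Z$ can be chosen continuous, and for large $i$ they are surjective on fundamental groups.

We use finite covers of $Z$ by small balls, and the corresponding covers of $X_i$. Partitions of unity $\chi_a$ are built from distance functions, so they are uniformly Lipschitz and converge uniformly. For a real Čech $2$-cocycle $c$, the class $\psi_i^*c$ is represented by
$$\gamma_i(c)=\sum c_{abd}\,\chi_a\,d\chi_b\wedge d\chi_d,\qquad|\gamma_i(c)|\le C|c|.\tag{4.1}$$
These forms and their powers converge weakly to the corresponding form $\gamma(c)$ on $R$ and its powers. Let $p_i(c)$ be the orthogonal projection of $\gamma_i(c)$ to the parallel $2$-forms of $X_i$. The class $\psi_i^*c$ is of type $(1,1)$ exactly when $p_i(c)$ is.

On a fine cover the potentials of $\omega$ satisfy $\phi_a-\phi_b=\operatorname{Re}f_{ab}$ with $f_{ab}$ holomorphic. Then $\delta f=\sqrt{-1}\,c_\omega$ for a real cocycle $c_\omega$. The Čech–de Rham construction gives
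$$\omega-\gamma(c_\omega)=dA\quad\text{with }A\text{ bounded}.\tag{4.2}$$
The cut-off functions of Section 2 justify Stokes' theorem on $R$ for bounded forms with bounded differential.

**Lemma 4.1.** *The nonzero eigenvalues of the Laplacian on $1$-forms of $X_i$ are bounded away from zero.*

*Proof.* Otherwise, along a subsequence, there are $b_1(X_i)+1$ orthonormal eigenforms whose eigenvalues tend to zero. By Bochner's formula and Moser iteration they are bounded, and they converge to orthonormal parallel forms on $R$.

Since $\omega$ has finite mass on a resolution $\tilde Z$, the $(1,0)$-parts of these forms are square integrable there. They therefore extend to closed holomorphic forms. We obtain $b_1(X_i)+1$ independent classes in $H^1(\tilde Z,\mathbf R)$. This group equals $H^1(Z,\mathbf R)$, because the singularities are rational. That contradicts $b_1(Z)\le b_1(X_i)$. ∎

**Lemma 4.2.** *Let $f$ be a holomorphic $1$-cochain on $Z$ with $\delta f=\sqrt{-1}\,c$, where $c$ is real. Let $c_i\to c$ be real cocycles with $\psi_i^*c_i$ of type $(1,1)$. Then, on a refinement depending only on $(Z,I,f)$:*

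1. *there are holomorphic cochains $f^i\to f$ on $X_i$ with $\delta f^i=\sqrt{-1}\,c_i$;*
2. *if $f$ is the cochain of $\omega$, then for large $i$ there are continuous plurisubharmonic functions $u_a$ with $u_a-u_b=\operatorname{Re}f^i_{ab}$, bounded in terms of $(Z,I,f)$. In particular $\psi_i^*c_i$ is nef.*

*Proof.* (1) After refining, lift $f$ to $\tilde f^i$ by Proposition 2.3. The holomorphic cocycle $e=\delta\tilde f^i-\sqrt{-1}\,c_i$ tends to zero, and its class in $H^2(X_i,\mathcal O)$ vanishes. Put
$$h_{ab}=\sum_d\chi_de_{dab},\qquad\theta_a=\sum_b\chi_b\bar\partial h_{ba}.$$
Then $\delta h=e$ and $\delta\theta=\bar\partial h$. The forms $\bar\partial\theta_a$ glue to a $\bar\partial$-exact $(0,2)$-form which tends to zero. By Lemma 4.1 it equals $\bar\partial\tau$ with $\|\tau\|_{L^2}\to0$.

On a further refinement, solve $\bar\partial v_a=\theta_a-\tau$ with $\|v_a\|_{L^2}\to0$. Take $f^i=\tilde f^i-h+\delta v$. The convergence is uniform on slightly smaller balls.

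(2) A partition of unity gives continuous functions $u_a'\to\phi_a$ with the required differences. For $x\in Z$, choose a member $U_a$ of the cover containing $x$ and a local embedding $G$ with $G(x)=0$. Lift $G$ to maps $G_i$ near the closure of a small neighbourhood $O_x=\{|G|<\varepsilon\}$.

For small $c'>0$, the function $\phi_a+c'(\varepsilon^2/2-|G|^2)$ is continuous and strictly plurisubharmonic. By [FN] and [Ri] it is uniformly approximated by functions $\Phi\circ G$, with $\Phi$ smooth and plurisubharmonic near $G(\overline{O_x})$. For a good approximation and large $i$, the function $\Phi\circ G_i-u'_a$ is positive over $\{|G|\le\varepsilon/2\}$ and negative over a neighbourhood of $\partial O_x$.

Cover $Z$ by finitely many of the inner sets, and let $w$ be the maximum of the corresponding functions. Then $u_a=u_a'+w$ has the required properties. A class containing a positive current with continuous potentials is nef. ∎

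**Construction 4.3.** Let $\beta$ be a parallel $2$-form on $X_i$ close to $\omega_i$. The orthogonal factor in the polar decomposition of $g_i^{-1}\beta$ is a parallel complex structure $I_\beta$ close to $I_i$. The form $\beta$ is of type $(1,1)$ for $I_\beta$. The parallel isomorphism $1-I_\beta I_i$ intertwines $I_i$ and $I_\beta$. So $(X_i,I_\beta)$ is again Calabi–Yau, with the same metric.

**Remark 4.4.** After passing to a subsequence, there are always cocycles $c_i\to c_\omega$ as in Lemma 4.2. Indeed, the spaces of parallel $2$-forms converge to a space $P$, and $p_i\to p:H^2(Z,\mathbf R)\to P$. For $\beta\in P$ near $\omega$, the structure $I_\beta$ is a limit structure. By (4.2) its Kähler form lies in the image of $p$. Differentiating at $\beta=\omega$, we see that this image contains all forms of type $(2,0)+(0,2)$ in $P$. So the maps $p_i^{0,2}$ converge to a surjection, and their kernels converge to its kernel. That kernel contains $c_\omega$.

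**Proposition 4.5.** *There are finitely many pairs $(I,\Psi)$ with the following properties.*

1. *$I$ is a limit structure, and $\Psi:(Z,I)\to\bar Z\subset\mathbf P^N$ is a birational morphism onto a variety with canonical singularities and trivial canonical bundle.*
2. *Every sequence in $\mathcal M$ converging to $Z$ has a subsequence which, for one of these pairs, carries Calabi–Yau structures $I_i\to I$ and holomorphic maps $\Psi_i:X_i\to\mathbf P^N$ converging uniformly to $\Psi$.*

*Proof.* Fix a limit structure $I^0$, with Kähler form $\omega$. By compactness it is enough to find one pair which serves all sequences whose limit structure is close to $I^0$.

*Rotation.* Let $\ell$ be a rational cocycle close to $c_\omega$. For such a sequence, (4.2) shows that $p_i(\ell)$ is close to $\omega_i$. Give $X_i$ the structure $I_{p_i(\ell)}$. Then $\psi_i^*\ell$ is of type $(1,1)$.

Suppose that $\ell$ and the limit structure are close enough to $c_\omega$ and $I^0$. Then for all large $i$ there are $f^i$ and $u_a$ as in Lemma 4.2, with $\delta f^i=\sqrt{-1}\,\ell$, on a fixed cover and with fixed bounds. Otherwise a diagonal sequence of counterexamples would converge to $(Z,I^0)$ and contradict that lemma.

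Fix such an $\ell$ and pass to a limit. We obtain a limit structure $I$, a holomorphic cochain $f$ on $(Z,I)$ with $\delta f=\sqrt{-1}\,\ell$, and bounded plurisubharmonic functions with differences $\operatorname{Re}f_{ab}$.

The structure $I$ does not depend on the sequence. Indeed, $f$ exhibits $\gamma(\ell)^{0,2}$ as $\bar\partial$ of a bounded form. So the projection of $\gamma(\ell)$ to *all* parallel $2$-forms on $R$ is of type $(1,1)$ for $I$. This projection is close to $\omega$, hence positive. Thus $I$ is the orthogonal factor in its polar decomposition.

*A line bundle.* For divisible $m$, the functions $\exp(2\pi mf_{ab})$ define a line bundle on $(Z,I)$ with a bounded semipositive metric. Fix one such bundle $L$, to be used for all the sequences. It is nef, and $L^n>0$ because $\ell$ is close to $c_\omega$. So $Z$ is Moishezon.

A Kähler Moishezon space with rational singularities is projective [Na]. By the base point free theorem, after enlarging $m$ the bundle $L$ defines a morphism $\Psi$ as in (1). By Kawamata–Viehweg vanishing, $H^1(Z,L)=0$.

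*Lifting the sections.* Lemma 4.2(1) gives line bundles $L_i$ on $X_i$ whose transition functions converge to those of $L$. Give them convergent Hermitian metrics. Let $\lambda_i>0$ be the best constant in
$$\|\bar\partial s\|_{L^2}\ge\lambda_i\operatorname{dist}_{L^2}(s,H^0(L_i)).$$
Suppose that $\lambda_i\to0$. Choose $s_i$ with $\|\bar\partial s_i\|=1$ and distance at least $1/(2\lambda_i)$ from $H^0(L_i)$. Solve $\bar\partial v_a=\bar\partial s_i$ locally, with $v_a$ bounded in $L^2$.

A subsequence of the holomorphic cocycles $v_a-v_b$ converges to a cocycle on $Z$. As $H^1(Z,L)=0$, the limit has the form $h_a-h_b$. After refining, lift $h_a$ to $h^i_a$. The sections $s_i'=\sum\chi_a(v_a-h_a^i)$ are bounded in $L^2$, and $\|\bar\partial(s_i-s_i')\|\to0$. So $s_i$ has distance at most $C+o(1)/\lambda_i$ from $H^0(L_i)$, a contradiction.

Thus the $\lambda_i$ are bounded below. Transplanting and correcting, we obtain every section of $L$ as a uniform limit of holomorphic sections of $L_i$. These define $\Psi_i$. ∎

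## 5. Limiting Mixed Hodge Structure and the Completion

We need three more known theorems.

**Theorem (Martinelli–Schreieder–Tasin [MST, Theorem 6]).** *Projective klt pairs $(X,D)$ of fixed dimension, with coefficients in a fixed finite set of rational numbers and with $K_X+D$ nef and big of fixed volume, form a bounded family.*

**Theorem (Demailly–Păun [DP]).** *Let $H$ be a Kähler class on a compact manifold. A real $(1,1)$-class $\beta$ is Kähler if $\int_Y\beta^kH^{\dim Y-k}>0$ for all irreducible subvarieties $Y$ and all $1\le k\le\dim Y$.*

**Theorem (Fu–Xiao [FX]).** *Nef classes $\beta,\beta'$ on a compact Kähler $n$-fold with $\beta^n=\beta^{n-1}\beta'=\beta'^n>0$ are equal.*

**Construction 5.1.** Fix a pair $(I,\Psi)$ and a sequence as in Proposition 4.5. Let $\alpha_i$ be the Kähler class of $(g_i,I_i)$, and let $L_i=\Psi_i^*\mathcal O(1)$. The maps $\Psi_i$ have bounded gradients, so the cycles $\Psi_{i*}[X_i]$ converge to $[\bar Z]$. For large $i$ the number $L_i^n$ is fixed, and $\alpha_iL_i^{n-1}$ is bounded. Here and below, bounds depend only on $(Z,I,\Psi)$.

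Apply [MST] to $X_i$ and one half of a general member of $|L_i|$. This gives very ample classes $H_i$ with $H_i^n$ and $L_iH_i^{n-1}$ bounded. By the Khovanskii–Teissier inequalities $H_iL_i^{n-1}$ is bounded, and
$$(\alpha_i+H_i+L_i)^n\le\frac{\big((\alpha_i+H_i+L_i)L_i^{n-1}\big)^n}{(L_i^n)^{n-1}}\le C.\tag{5.1}$$

The graphs of the $\Psi_i$ therefore have bounded degree. So the triples $(X_i,H_i,\Psi_i)$ are fibres, over points $t_i$, of a smooth projective family of Calabi–Yau manifolds with polarization $H$ and a map to $\mathbf P^N$. Its base $S$ is a finite union of smooth varieties and *does not depend on the sequence*.

Pass to a finite étale cover of $S$ so that local monodromies are unipotent. Choose a normal crossing compactification $\bar S$ on which the map to the Chow variety of $\mathbf P^N$ is a morphism. Let $E\subset\bar S$ be the fibre over $[\bar Z]$. The points $t_i$ accumulate only on $E$.

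For a coordinate polydisc $\mathbf D\subset\bar S$ put $\mathbf D^\circ=\mathbf D\cap S$. Let $d_S$ be the length pseudodistance of $|\cdot|_{WP}$ on $\mathbf D^\circ$.

**Lemma 5.2.** *The set $E$ is a finite union of pieces with the following property. Each piece lies in a polydisc $\mathbf D$ for which $\mathbf D^\circ$ has finite $d_S$-diameter. If $t_i,t_i'\in\mathbf D^\circ$ converge to points of the same piece, then $d_S(t_i,t_i')\to0$.*

*Proof.* Let $s\in E$, and choose coordinates centred at $s$ in which the boundary is $z_1\cdots z_k=0$. Let $N_j$ be the monodromy logarithms on $H^n$. Write a frame of the extended bundle $F^n$ as
$$\Omega=\exp\Big(\sum\frac{\log z_j}{2\pi\sqrt{-1}}N_j\Big)a(z),$$
with $a$ holomorphic and nonzero. The Hodge norms of frames of the canonical extension and of its dual grow at most like a power of $\Lambda=\prod_j|\log|z_j||$ ([Sch], [CKS]).

*The limit line.* Since $\bar Z$ has rational singularities, $H^n(\bar Z,\mathbf C)\to H^n(\bar Z,\mathcal O)$ is onto [Ko, Theorem 12.3]. The image of $H^n(\bar Z)$ in the cohomology of a resolution is therefore a Hodge substructure containing $H^{0,n}$ and $H^{n,0}$. Fix $e\in H^n(\bar Z,\mathbf C)$, of type $(n,0)$ in Deligne's splitting, which pulls back to the volume form.

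Restrict the family to the diagonal disc through $s$. Take a semistable reduction on which the map to $\mathbf P^N$ is a morphism. Its central fibre $\mathcal X_0$ maps to $\bar Z$, and one component maps birationally. So $e$ has nonzero image in $F^nGr_nH^n(\mathcal X_0)$. By the Clemens–Schmid argument of [Ha, Section 3], this space is isomorphic to $F^nGr_n$ of the limiting mixed Hodge structure.

Hence the line $\mathbf Ca(s)$ is spanned by the image of $e$ under a rational morphism of mixed Hodge structures. This has two consequences. First, $a(s)$ has type $(n,0)$, so it is killed by all $N_j$, and $\|\Omega\|$ is bounded on the disc. Second, in a flat rational basis the limit lines at points of $E$ take only countably many values.

*Regularity of $\nabla\Omega$.* The function $\varphi=-\log\|\Omega\|^2$ is plurisubharmonic and is $O(1+\log\Lambda)$. Apply the maximum principle to $\varphi+\varepsilon\log|z_1\cdots z_k|$ and let $\varepsilon\to0$. This shows that $\varphi$ is bounded above, so it extends plurisubharmonically across the boundary.

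Suppose that $N_ja\not\equiv0$ on $\{z_j=0\}$. At a general point of this divisor $a$ has type $(n,d)$ with $d>0$, so $\|\Omega\|\to\infty$ on a transversal disc. Then $\varphi=-\infty$ on the whole divisor, including $s$. This contradicts the boundedness of $\|\Omega\|$ on the diagonal disc.

So $z_j$ divides $N_ja$, and $\nabla\Omega$ has holomorphic coefficients in the canonical extension. On a small polydisc it follows that
$$|v|_{WP}\le C\Lambda^M|v|.\tag{5.2}$$
Move the boundary coordinates radially and simultaneously to a fixed modulus, and then along a torus. By (5.2), $\mathbf D^\circ$ has finite diameter. In the same way, the points within $\varepsilon$ of a given point of $\mathbf D$ form a set of $d_S$-diameter $O(\varepsilon|\log\varepsilon|^{M'})$.

*The pieces.* Divide the compact set $E$ into finitely many connected real analytic manifolds, each lying in one such polydisc and in one stratum of $\bar S$. Along a piece the limit line varies continuously in a countable set, so it is flat. Thus $\nabla_v\Omega$ is proportional to $\Omega$ for $v$ tangent to the piece.

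Take a path in a piece, and replace its vanishing boundary coordinates by $\varepsilon$. Along the new path, $\nabla_v\Omega$ is $O(\varepsilon)$ modulo $\Omega$ in the canonical extension. Its length is therefore $O(\varepsilon|\log\varepsilon|^{M'})$. This proves the lemma. ∎

Fix such a polydisc, and let $\|\cdot\|_H$ be the Hodge norm on $H^2$ for the polarized metric. A holomorphic $2$-form $\sigma$ is parallel, so $\|\mu\lrcorner\sigma\|\le C\|\mu\|\|\sigma\|$. The differential of the period map of $H^2$ is therefore bounded by $C|\cdot|_{WP}$. Hence flat classes $\eta$ satisfy
$$\big|d\log\|\eta\|_H\big|\le C|\cdot|_{WP}.$$
A nonzero monodromy logarithm would give a flat class whose norm tends to zero along a radius [Sch], and radii have finite length. So the local system $H^2$ is trivial on $\mathbf D^\circ$. As the diameter is finite, the norms $\|\cdot\|_H$ are uniformly equivalent to one fixed norm.

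**Construction 5.3.** Along a path $t(u)$, *transport* a real $(1,1)$-class by requiring that $\beta(u)$ be of type $(1,1)$ and that $\dot\beta$ be of type $(2,0)+(0,2)$. This transport is linear and fixes $H$. For reasons of type it preserves all intersection numbers of transported classes. In particular it preserves $\|\cdot\|_H$.

The locus where a flat integral homology class is represented by an effective cycle is analytic. Call a point *very general* if it lies on none of the countably many proper loci of this kind. Suppose that $\beta(0)$ is Kähler and that $t(u)$ is very general for all $u>0$.

The class of a subvariety $Y\subset X_{t(u)}$ is then effective along the whole path. For reasons of type, $\int_Y\beta^kH^{\dim Y-k}$ is constant along the path, and so it is positive. By [DP], $\beta(u)$ is Kähler. Adding $\varepsilon H$ shows that nef classes stay nef. Generic polygonal paths from a given point have the required property, and they can be chosen with almost minimal length.

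**Lemma 5.4.** *Let $t_i,t_i'\in\mathbf D^\circ$ satisfy $d_S(t_i,t_i')\to0$. Let $\alpha_i,\alpha_i'$ be Kähler classes of volume one on the two fibres, with the same limit in $H^2$. Then their Ricci-flat metrics satisfy $d_{WP}(g_i,g_i')\to0$.*

*Proof.* Transport both classes to a common very general point, along paths as in Construction 5.3 whose lengths tend to zero. On these paths $\|\dot\beta\|_H\le C|\dot t|_{WP}$. The form representing $\dot\beta^{2,0}$ is parallel for the polarized metric, so
$$\int\dot\beta^{2,0}\dot\beta^{0,2}\beta^{n-2}\le C\|\dot\beta\|_H^2\int H^2\beta^{n-2}\le C|\dot t|^2_{WP}.$$
By Lemma 1.3 the corresponding paths in $\mathcal M$ have lengths tending to zero.

The two transported classes are Kähler on the same manifold, and they still have the same limit. By Lemma 1.3 again, the segment joining them, normalized to volume one, has length tending to zero. ∎

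**Lemma 5.5.** *Suppose that the points $t_i$ of Construction 5.1 lie in $\mathbf D^\circ$. For large $i$ the maps $\psi_i^*:H^2(Z,\mathbf R)\to H^2(X_i,\mathbf R)$ belong to a finite set which is independent of the sequence. Along a subsequence, $\psi_i^*=\psi^*$ is constant and $\alpha_i\to\psi^*c_\omega$, where $\omega$ is the Kähler form of $(Z,I)$.*

*Proof.* Let $c$ be one of finitely many generators of $H^2(Z,\mathbf Z)$, and put $\eta=\psi_i^*c$. By (4.1), both $\eta$ and $\eta^{2,0}$ have representatives which are pointwise bounded for $g_i$. Hence
$$|\eta H^{n-1}|\le C\alpha_iH^{n-1},\qquad|\eta^2H^{n-2}|+\eta^{2,0}\eta^{0,2}H^{n-2}\le C\alpha_i^2H^{n-2}.$$
By (5.1) and the Hodge–Riemann relations, $\|\eta\|_H$ is bounded. As $\eta$ is integral, this proves the first claim. In the same way $\|\alpha_i\|_H$ is bounded.

By Remark 4.4 and Lemma 4.2, there are $c_i\to c_\omega$ such that $\alpha_i'=\psi^*c_i$ is nef. By (4.2) and Stokes' theorem, for every $k$,
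$$\alpha_i^k\,\alpha_i'^{\,n-k}\longrightarrow\int_R\omega^k\wedge\gamma(c_\omega)^{n-k}=\int_R\omega^n.$$

Transport $\alpha_i$ and $\alpha_i'$ along the same path to one fixed very general fibre. A subsequence converges there to nef classes $\beta,\beta'$ with $\beta^n=\beta^{n-1}\beta'=\beta'^n>0$. By [FX], $\beta=\beta'$. Transport is an isometry, so $\|\alpha_i-\alpha_i'\|_H\to0$. ∎

We can now prove the main result, in the following form.

**Theorem 5.6.** *For each $Z\in\mathcal Z$ there is a finite set $\Sigma_Z\subset\overline{\mathcal M}$ with the following property. Every sequence in $\mathcal M$ which converges to $Z$ in the Gromov–Hausdorff sense has a subsequence which converges for $d_{WP}$ to a point of $\Sigma_Z$.*

*Proof.* After passing to a subsequence, we attach three data to the sequence:

* a pair $(I,\Psi)$ from Proposition 4.5;
* a piece of $E$ from Lemma 5.2 which contains $\lim t_i$;
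* a map $\psi^*$ from Lemma 5.5.

There are finitely many possible data. For two sequences with the same data, $d_S(t_i,t_i')\to0$, and both sequences of Kähler classes tend to $\psi^*c_\omega$. By Lemma 5.4, $d_{WP}(g_i,g_i')\to0$.

Applied to two subsequences of one sequence, this shows that the sequence is Cauchy. It also shows that the limit depends only on the data. ∎

*Proof of the Theorem in the Introduction.* The map $\Pi$ is continuous by Proposition 1.2. By Theorem 5.6 it is surjective, and $\Pi^{-1}(Z)\subset\Sigma_Z$ is finite.

Let $x_j\in\overline{\mathcal M}$ be points for which the diameters of $\Pi(x_j)$ are bounded. Choose $g_j\in\mathcal M$ within $1/j$ of $x_j$. By Gromov's compactness theorem and Theorem 5.6, a subsequence converges. So the sets $\{\operatorname{diam}\Pi\le D\}$ are compact, and $\Pi$ is proper. Together with Proposition 1.2 this gives (2).

If a degeneration converges in $\overline{\mathcal M}$, it converges to a point of $\mathcal Z$, which has the stated structure by Theorem 3.2. Conversely, suppose that it converges to a compact space $Z$. Its tails are connected and relatively compact in $\overline{\mathcal M}$. So its limit set is a nonempty connected subset of the finite set $\Pi^{-1}(Z)$, and hence is one point. This proves (1). ∎

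## 6. Examples

*Case 1. Semistable degenerations.* Consider a polarized semistable degeneration over a disc with coordinate $s$. If a component of the central fibre has $h^{n,0}\neq0$, then $NF^n_\infty=0$ by [Ha]. So (5.2) holds, and the degeneration converges in $\overline{\mathcal M}$.

If there is no such component, the diameter at volume one is comparable to $|\log|s||^{1/2}$ by Li–Tosatti [LT]. Proposition 1.2 then gives
$$d_{WP}(g_{s_0},g_s)\ge c\log|\log|s||-C.$$
So for these degenerations our criterion is Hayakawa's. It remains valid when paths may leave the family and change the Kähler class.

*Case 2. Surfaces.* Canonical surface singularities are rational double points. For K3 surfaces the Theorem therefore says that the points at finite distance correspond to orbifolds, in agreement with [KT] and [An]. The proof above uses no Torelli theorem, and it applies equally to hyperkähler manifolds of higher dimension.

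*Case 3. Nodal threefolds.* A general quintic threefold containing a plane has sixteen nodes. It has a smoothing and a projective small resolution. By Rong–Zhang [RZ], the polarized metrics on the smoothing converge to a compact space $Z$. The metrics on the resolution converge to the same $Z$ as their classes tend to the hyperplane class.

By the Theorem, both degenerations converge in $\overline{\mathcal M}$. The two manifolds have different Euler numbers, so the two limits are different points of $\Pi^{-1}(Z)$. Thus "finite fibres" cannot be replaced by "injective".
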